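\documentclass[11pt,twoside,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title[Real analyticity of Levi-flats]
{Real analyticity of Levi-flat real hypersurfaces without invariant transverse measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\F{\mathcal{F}}
\newcommand\Cl{\mathcal{C}}
\newcommand{\pa}{\partial}
\newcommand{\opa}{\overline\pa}
\newcommand{\ol}{\overline}

\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\begin{abstract}
We prove that a smooth closed Levi-flat real hypersurface in a complex surface or a K\"ahler manifold is real-analytic unless its Levi foliation carries an invariant transverse measure. Finitely many derivatives suffice, and their number is given by a curvature condition: two in del Pezzo surfaces, three in K3 surfaces. Using this and an integral formula for the normal bundle, we show that every $\Cl^2$ closed Levi-flat real hypersurface in a del Pezzo surface is a union of fibers of a conic bundle, and that every $\Cl^3$ one in a projective K3 or Enriques surface has an invariant transverse measure.
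\end{abstract}

\maketitle

\section{Introduction}

Levi-flatness implies no local regularity, since $\C\times\gamma\subset\C^2$ is Levi-flat for every plane curve $\gamma$. Problems on closed Levi-flat real hypersurfaces have therefore been studied separately in the real-analytic case, where the Levi foliation extends holomorphically, and in the smooth case, where one uses $\opa$-estimates. Non-existence in $\C\PP^n$, $n\geq3$, is due to Lins Neto \cite{L} in the first case and to Siu \cite{Si} in the second. For K\"ahler manifolds of dimension at least three and positive normal bundle, the corresponding results are due to Brunella \cite{B1} and to Biard and Iordan \cite{BI}.

Surfaces are harder; see the survey \cite{Sh}. In $\C\PP^2$ the real-analytic problem leads to the minimal set problem of \cite{CLS}, which Corr\^ea and Reis \cite{CR} recently solved for the Jouanolou foliations. Under weak regularity, Adachi and Brinkschulte obtained the following restriction.

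\begin{Theorem*}[\cite{AB}]
On an oriented closed Levi-flat real hypersurface of class $\Cl^2$ in $\C\PP^2$ with the Fubini--Study metric, the totally real Ricci curvature is at most $-4$ at some point.
\end{Theorem*}

Our purpose is to show that, in the absence of an invariant transverse measure, the smooth and real-analytic cases coincide in every complex surface and every K\"ahler manifold. We write $N$ for the holomorphic normal bundle of the Levi foliation. Negativity along the leaves is defined in \S\ref{subsect:positive}; in a surface it has its usual meaning.

\begin{MainTheorem}
Let $X$ be a complex surface or a K\"ahler manifold, not necessarily compact. Let $M\subset X$ be an oriented closed Levi-flat real hypersurface whose Levi foliation has no invariant transverse measure. If $M$ is of class $\Cl^\infty$, then $M$ is real-analytic.

The same holds if $M$ is of class $\Cl^k$, $k\geq2$, and $(T^{1,0}M)^*\otimes N^{1-k}$ is negative along the leaves. For a surface this bundle is $K_X\otimes N^{2-k}$, so one can take $k=2$ if $K_X$ is negative and $k=3$ if $K_X$ is seminegative.
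\end{MainTheorem}

The hypothesis on measures cannot be dropped: consider the preimage of a smooth non-analytic Jordan curve under a holomorphic fibration. It is satisfied by the flat circle bundles with non-elementary monodromy in $\mathrm{PSL}_2(\R)$, which lie in ruled surfaces; see \cite{DD} for related examples. We do not know whether the bound on $k$ is optimal.

The Main Theorem gives access to algebraic methods, with the following consequences.

\begin{Theorem}\label{classification}
Let $M$ be an oriented connected closed Levi-flat real hypersurface in a projective surface $X$.
\begin{enumerate}
\item If $X$ is a del Pezzo surface and $M$ is of class $\Cl^2$, then $M$ is the preimage of a Jordan curve under a conic bundle $X\to\C\PP^1$.
\item If $K_X$ is numerically trivial and $M$ is of class $\Cl^3$, then $M$ has an invariant transverse measure.
\item If $X$ has Picard number one and $M$ is of class $\Cl^\infty$, then $M$ has an invariant transverse measure. If $b_2(X)=1$, no such $M$ exists.
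\end{enumerate}
\end{Theorem}

Since $\C\PP^2$ has no conic bundle, (1) includes the non-existence of the hypersurfaces considered in \cite{AB}. Part (3) applies to fake projective planes. Levi-flats with invariant measure do occur in projective K3 surfaces \cite{KU}, and we do not classify them.

Earlier results pointed to a gap between finite and infinite differentiability. Ohsawa and Sibony \cite{OS} embedded Levi-flat CR manifolds with a positive line bundle into projective spaces by $\Cl^k$ maps for every finite $k$, and Adachi \cite{A} showed that $k=\infty$ can fail. The Main Theorem is also analogous to the rigidity of Anosov foliations above a critical regularity \cite{HK}. We know of no earlier theorem deducing real analyticity of a Levi-flat from its dynamics.

\medskip

The proof runs as follows. We regard the slope of the leaves as a CR function and differentiate it transversally. Its $j$-th derivative transforms like a section of $(T^{1,0}M)^*\otimes N^{1-j}$, up to terms of lower order (Proposition \ref{law}). By a theorem of Deroin and Kleptsyn \cite{DK}, $N$ is positive, so these bundles become more negative as $j$ grows. The maximum principle then gives derivatives of all orders (Proposition \ref{regular}) and bounds them geometrically (Proposition \ref{converge}). The latter step is modeled on convergence theorems for formal neighborhoods with positive normal bundle, as in \cite{CoG}. For Theorem \ref{classification} we solve a Liouville-type equation on the complement of $M$ and obtain $N^2\leq0$ (Theorem \ref{integral}).

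\medskip

We fix notation in \S\ref{sect:prelim} and derive the transformation law in \S\ref{sect:law}. The gain of derivatives is proved in \S\ref{sect:regular} and the Main Theorem in \S\ref{sect:main}. The integral formula occupies \S\ref{sect:integral} and is applied in \S\ref{sect:surfaces}.

\section{Preliminaries for local arguments}\label{sect:prelim}

Until the end of \S\ref{sect:main}, $X$ has dimension $n\geq2$ and carries a hermitian metric, K\"ahler if $n\geq3$. The leaves of a Levi-flat are then K\"ahler. We let $M\subset X$ be an oriented closed Levi-flat real hypersurface of class $\Cl^k$, $k\geq2$, without invariant transverse measure.

\subsection{Charts}
By Barrett and Forn\ae ss \cite{BF}, the Levi foliation is of class $\Cl^k$. Thus $M$ is covered by \emph{charts}: holomorphic coordinates $(z,w)\in\C^{n-1}\times\C$ in which
\[
M=\{w=f(z,t)\},\qquad \pa_tf\neq0,
\]
where $t$ is real and $f$ is of class $\Cl^k$ and holomorphic in $z$. We use $(z,t)$ as coordinates on $M$. The plaques are the sets $\{t=\mathrm{const}\}$.

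A function is \emph{CR} if it is continuous and holomorphic in $z$. It is \emph{leafwise smooth} if all its derivatives in $z,\ol z$ are continuous in $(z,t)$. By Cauchy's formula, the $z$-derivatives of a CR function of class $\Cl^j$ are of class $\Cl^j$, and the $t$-derivative of a CR function of class $\Cl^1$ is CR.

The bundle $N=T^{1,0}X|_M/T^{1,0}M$ has the local frames $\pa_w$ and $\pa_t=(\pa_tf)\pa_w$. A change of chart multiplies $\pa_t$ by a factor that is constant on plaques.

\subsection{Positivity of the normal bundle}\label{subsect:positive}
Let $\Delta$ be the trace of $i\pa\opa$ along the leaves, a positive multiple of their Laplace--Beltrami operator. We call a CR vector bundle \emph{negative along the leaves} if it has a leafwise smooth hermitian metric and a constant $c>0$ such that
\[
\Delta\log|s|\geq c
\]
for every nonvanishing holomorphic section $s$ over an open subset of a leaf. For any leafwise smooth metric, Bochner's formula and compactness give $\Delta\log|s|\geq-C$.

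For a leafwise smooth metric $h$ on $N$, the function $\Delta\log|\pa_t|_h$ is independent of the chart. A probability measure on $M$ is \emph{harmonic} if it annihilates $\Delta\varphi$ for all leafwise smooth $\varphi$. The integral of $\Delta\log|\pa_t|_h$ against an ergodic harmonic measure is, up to a positive factor, its Lyapunov exponent. We use the following result of \cite{DK}:

\medskip
{\it A codimension one foliation of class $\Cl^1$ of a compact manifold without invariant transverse measure has finitely many ergodic harmonic measures, and each has negative Lyapunov exponent.}
\medskip

The next consequence is known; see \cite{CG} for real-analytic hypersurfaces in surfaces.

\begin{Lemma}\label{positive}
There are a leafwise smooth metric $h$ on $N$ and $c>0$ with $\Delta\log|\pa_t|_h\leq-c$.
\end{Lemma}

\begin{proof}
Start with any metric and put $F=\Delta\log|\pa_t|_h$. Suppose that no function $F+\Delta\varphi$ is everywhere negative. The Hahn--Banach theorem then gives a harmonic measure $\mu$ with $\int F\,d\mu\geq0$, contrary to the result just quoted. So $F+\Delta\varphi<0$ for some $\varphi$, and we multiply the norm by $e^\varphi$.
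\end{proof}

We fix this metric and put
\[
E_j=(T^{1,0}M)^*\otimes N^{1-j}=E_0\otimes N^{-j}.
\]
Fix also a metric on $E_0$. Holomorphic sections of $E_j$ then satisfy
\begin{equation}\label{growth}
\Delta\log|s|\geq cj-C .
\end{equation}
Thus $E_j$ is negative for large $j$. If $E_k$ is negative, so is $E_j$ for all $j\geq k$. For $n=2$, adjunction gives $E_j=K_X\otimes N^{2-j}$. It therefore suffices to prove the Main Theorem when $M$ is of class $\Cl^k$ and $E_k$ is negative.

\subsection{A maximum principle}\label{subsect:max}
Choose finitely many charts $V_\alpha\subset M$ and compact sets $Q'_\alpha\subset\operatorname{int}Q_\alpha$, $Q_\alpha\subset V_\alpha$, such that the $Q'_\alpha$ cover $M$. Choose $\rho>0$ so that, for $x=(z,t)\in Q_\alpha$, the ball
\[
B_\alpha(x)=\{(\zeta,t):|\zeta-z|\leq\rho\}
\]
stays in a fixed compact subset of $V_\alpha$. Let $S_\alpha(x)$ be its boundary in the plaque.

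\begin{Lemma}\label{max}
There is $\kappa>0$ with the following property. Let $x\in Q_\alpha$ and let $q\geq0$ be continuous on $B_\alpha(x)$. Suppose that $q$ is smooth and $\Delta\log q\geq\lambda>0$ where $q>0$. Then $q(x)\leq e^{-\kappa\lambda}\max_{S_\alpha(x)}q$.
\end{Lemma}

\begin{proof}
Choose $\kappa$ so that $\kappa\rho^{-2}\Delta|\zeta-z|^2<1$ on all these balls. The function $\log q-\kappa\lambda\rho^{-2}|\zeta-z|^2$ then has no finite interior maximum.
\end{proof}

\section{A transformation law}\label{sect:law}

In a chart, $T^{1,0}M$ is the kernel of $dw-g\cdot dz$, where $g=\pa_zf$ takes values in $\C^{n-1}$. We call $g$ the \emph{slope}. It is a CR function of class $\Cl^k$. Put
\[
D=(\pa_tf)^{-1}\pa_t,\qquad a_j=D^jg/j! .
\]
So $D$ is the derivative with respect to $w$ along the curves $M\cap\{z=\mathrm{const}\}$.

We say that \emph{the slope has $j$ derivatives} if $a_0,\dots,a_{j-1}$ are of class $\Cl^1$ in every chart. Then $a_j$ is defined and CR. This holds for $j=k$. For larger $j$ the condition makes sense without any further smoothness of $M$.

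Suppose that the slope has $j\geq1$ derivatives. For $m\leq j$ and fixed $t$, consider the holomorphic function
\[
G^m_t(z,w)=\sum_{i=0}^m a_i(z,t)\,(w-f(z,t))^i .
\]
Differentiating $s\mapsto G_s^{j-1}(z,w)$ and integrating from $t$ to $t'$, we find for $w=f(z,t')$ that
\begin{equation}\label{taylor}
g(z,t')-G_t^{j-1}(z,w)=j\int_t^{t'}a_j(z,s)\,(w-f(z,s))^{j-1}\,\pa_sf(z,s)\,ds .
\end{equation}
Since $a_j$ is continuous, $g-G^j_t=o(|t'-t|^j)$ on $M$, locally uniformly.

Now take two charts $\alpha,\beta$ and a point $y$ in their overlap. A complex hyperplane at a point $Y\in X$ with slope $G$ in chart $\beta$ has slope $\Phi(Y,G)$ in chart $\alpha$. Here $\Phi$ is holomorphic near $(y,g^\beta(y))$. Let $Y(\xi)$ be the point with $\alpha$-coordinates $(z_\alpha(y),w_\alpha(y)+\xi)$, and put $t=t_\beta(y)$.

\begin{Proposition}\label{law}
We have $a_j^\alpha=m_j^{\alpha\beta}a_j^\beta+b_j^{\alpha\beta}$, where $m_j^{\alpha\beta}$ is the transition matrix of $E_j$ for the frames $dz_i\otimes\pa_w\otimes(dw)^j$, and $b_j^{\alpha\beta}(y)$ is the coefficient of $\xi^j$ in
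\begin{equation}\label{b}
\Phi\big(Y(\xi),G_t^{\beta,j-1}(Y(\xi))\big).
\end{equation}
Both $m_j^{\alpha\beta}$ and $b_j^{\alpha\beta}$ are CR and of class $\Cl^1$.
\end{Proposition}

\begin{proof}
The holomorphic functions $\sum_{i\leq j}a_i^\alpha(y)\xi^i$ and $\Phi(Y(\xi),G_t^{\beta,j}(Y(\xi)))$ both differ from $g^\alpha$ by $o(|\xi|^j)$ on the arc $\{\xi:Y(\xi)\in M\}$. Hence their Taylor coefficients agree up to order $j$.

Along $Y(\xi)$ we have $w_\beta-f_\beta(z_\beta,t)=\ell\xi+O(\xi^2)$, where $\ell$ is defined by $\pa_{w_\alpha}=\ell\,\pa_{w_\beta}$ in $N_y$. Therefore
\[
G_t^{\beta,j}-G_t^{\beta,j-1}=a_j^\beta(y)\ell^j\xi^j+O(\xi^{j+1}).
\]
This gives the formula with $m_j^{\alpha\beta}=\ell^j\,\pa_G\Phi(y,g^\beta(y))$. The tangent space at $T^{1,0}_yM$ to the variety of hyperplanes is $\mathrm{Hom}(T^{1,0}_yM,N_y)$, so $\pa_G\Phi$ is the transition matrix of $E_0$.

Finally, $m_j^{\alpha\beta}$ and $b_j^{\alpha\beta}$ are holomorphic expressions in $y$ and finitely many $z$-derivatives of $f_\beta,a_0^\beta,\dots,a_{j-1}^\beta$. All of these are CR and of class $\Cl^1$.
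\end{proof}

\section{Differentiability over negative bundles}\label{sect:regular}

The gain of one derivative is a consequence of the following linear statement.

\begin{Proposition}\label{regular}
Let $E$ be a CR vector bundle, negative along the leaves, with transition matrices $m_{\alpha\beta}$ of class $\Cl^1$. Let $u_\alpha$ be vector-valued CR functions on $V_\alpha$ such that $u_\alpha-m_{\alpha\beta}u_\beta$ is of class $\Cl^1$ on each overlap. Then each $u_\alpha$ is of class $\Cl^1$.
\end{Proposition}

\begin{proof}
Decrease $c$ so that it also serves as the constant of negativity of $E$. For $x=(z,t)\in V_\alpha$ and small real $\tau$, put
\[
\delta_\alpha(x,\tau)=u_\alpha(z,t+\tau)-u_\alpha(z,t).
\]
For fixed $t$ and $\tau$, we regard this as a holomorphic section of $E$ over the plaque.

In another chart $\beta$, the point $(z,t+\tau)$ has transverse coordinate $t_\beta(x)+\tau_\beta$, where $\tau_\beta=(dt_\beta/dt_\alpha)\tau+o(\tau)$. Its $z_\beta$-coordinate is a $\Cl^1$ function of $(x,\tau)$, and $\pa_{z_\beta}u_\beta$ is continuous. Hence
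\begin{equation}\label{change}
\delta_\alpha(x,\tau)=m_{\alpha\beta}(x)\,\delta_\beta(x,\tau_\beta)+\tau\,e_{\alpha\beta}(x)+o(\tau)
\end{equation}
uniformly on compact subsets of the overlap, with $e_{\alpha\beta}$ continuous.

\smallskip
\emph{Step 1: a Lipschitz bound.} Put $d_\alpha=|\tau|\,|\pa_{t_\alpha}|_h(x)$. For $\sigma,\varepsilon>0$, put
\[
\psi(d)=(d^\sigma+\varepsilon)^{-1/\sigma},\qquad q_\alpha(x,\tau)=|\delta_\alpha(x,\tau)|\,\psi(d_\alpha).
\]
As a function of $\log d$, the function $\log\psi$ has first derivative in $[-1,0]$ and second derivative in $[-\sigma,0]$. Along the plaques, $\Delta\log d_\alpha\leq0$, and the gradient of $\log d_\alpha$ is bounded independently of $\tau$. Thus $\Delta\log\psi(d_\alpha)\geq-C\sigma$. Fix $\sigma$ with $C\sigma\leq c/2$. Lemma \ref{max} gives
\begin{equation}\label{contract}
q_\alpha(x,\tau)\leq\vartheta\max_{y\in S_\alpha(x)}q_\alpha(y,\tau),\qquad \vartheta=e^{-\kappa c/2}<1,
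\end{equation}
for $x\in Q_\alpha$ and all $\varepsilon$.

Let $P_\varepsilon$ be the supremum of $q_\alpha(x,\tau)$ over all $\alpha$, $x\in Q_\alpha$ and $0<|\tau|\leq\tau_0$. It is finite because $\psi$ is bounded. Given $y\in S_\alpha(x)$, choose $\beta$ with $y\in Q'_\beta$. There is a constant $C_1\geq1$ with $|\tau_\beta|\leq C_1|\tau|$.

If $|\tau|\geq\tau_0/C_1$, then $q_\alpha(y,\tau)\leq C(\tau_0)$, since $\psi(d)\leq1/d$. Otherwise $|\tau_\beta|\leq\tau_0$. The ratio $d_\beta/d_\alpha$ tends uniformly to $1$ as $\tau\to0$, and $\psi(d_\alpha)/\psi(d_\beta)\leq\max(1,d_\beta/d_\alpha)$. So, for $\tau_0$ small independently of $\varepsilon$, \eqref{change} gives
\[
q_\alpha(y,\tau)\leq\vartheta^{-1/2}P_\varepsilon+C .
\]
By \eqref{contract}, $P_\varepsilon\leq\vartheta^{1/2}P_\varepsilon+C(\tau_0)$. Letting $\varepsilon\to0$, we see that $\delta_\alpha/\tau$ is bounded on $Q_\alpha$. By \eqref{change} it is locally bounded on $V_\alpha$.

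\smallskip
\emph{Step 2: convergence of the difference quotients.} Let $\Gamma_\alpha(x)\subset E_x$ be the set of limits of $\delta_\alpha(x_\nu,\tau_\nu)/\tau_\nu$ with $x_\nu\to x$ and $\tau_\nu\to0$. By \eqref{change}, $\Gamma_\alpha(x)$ is a translate of $(dt_\beta/dt_\alpha)\Gamma_\beta(x)$. Hence
\[
\gamma(x)=\operatorname{diam}\Gamma_\alpha(x)\big/|\pa_{t_\alpha}|_h(x)
\]
is a well-defined bounded function on $M$.

Let $x\in Q_\alpha$ and take two elements of $\Gamma_\alpha(x)$. By Montel's theorem, they are the values at $x$ of holomorphic sections $s_1,s_2$ over the plaque with $s_i(y)\in\Gamma_\alpha(y)$ for all $y$. Lemma \ref{max} applies to $|s_1-s_2|/|\pa_t|_h$ and gives $\gamma(x)\leq\vartheta\sup_M\gamma$. Therefore $\gamma=0$. Each $\Gamma_\alpha(x)$ is a single point, so $\pa_tu_\alpha$ exists and is continuous.
\end{proof}

\begin{Corollary}\label{all}
If $E_k$ is negative along the leaves, the slope has derivatives of all orders.
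\end{Corollary}

\begin{proof}
Suppose that it has $j\geq k$ derivatives. Since $E_j$ is negative, Propositions \ref{law} and \ref{regular} show that $a_j$ is of class $\Cl^1$ in the charts $V_\alpha$. By Proposition \ref{law}, the same holds in every chart.
\end{proof}

\section{Proof of the main theorem}\label{sect:main}

Assume that $E_k$ is negative, so that all $a_j$ are defined. We measure $a_j^\alpha$ as a section of $E_j$ with the metric of \eqref{growth}, and put
\[
A_j=\max_\alpha\max_{Q_\alpha}|a_j^\alpha|<\infty .
\]

\begin{Proposition}\label{converge}
There is $R>0$ such that $\sum_jA_jR^j<\infty$.
\end{Proposition}

\begin{proof}
All constants in this proof are independent of $j$ and of the small parameter $r>0$. Write $p_\alpha=|\pa_{w_\alpha}|_h$. The norm of $a_j^\alpha$ is comparable, uniformly in $j$, to $p_\alpha^{-j}$ times its Euclidean norm.

We first estimate $b_j^{\alpha\beta}(y)$ for $x\in Q_\alpha$ and $y\in S_\alpha(x)\cap Q'_\beta$. Use the notation of Proposition \ref{law}, and let $|\xi|\leq r/p_\alpha(y)$. Write $(z(\xi),w(\xi))$ for the $\beta$-coordinates of $Y(\xi)$. For small $r$, the point $(z(\xi),t)$ lies in $Q_\beta$. Since $|\ell|\,p_\beta(y)=p_\alpha(y)$, we have
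\[
|w(\xi)-f_\beta(z(\xi),t)|\;p_\beta(z(\xi),t)\leq R:=r(1+C_0r).
\]
Consequently
\[
|G_t^{\beta,j-1}(Y(\xi))-g^\beta(y)|\leq Cr+C\sum_{i=1}^{j-1}A_iR^i .
\]
The map $\Phi$ is holomorphic and bounded on a neighborhood of fixed size of $(y,g^\beta(y))$. So there is $\varepsilon_0>0$ such that, if $r$ is small and
\begin{equation}\label{small}
\sum_{i=1}^{j-1}A_iR^i\leq\varepsilon_0,
\end{equation}
then \eqref{b} is holomorphic and uniformly bounded for $|\xi|\leq r/p_\alpha(y)$. Cauchy's estimate gives $|b_j^{\alpha\beta}(y)|\leq C_2r^{-j}$ in the norm of $E_j$. By Proposition \ref{law},
\[
|a_j^\alpha(y)|\leq A_j+C_2r^{-j}.
\]

By \eqref{growth} and Lemma \ref{max}, there are $\kappa_1>0$ and $j_0$ such that
\[
|a_j^\alpha(x)|\leq e^{-\kappa_1j}\max_{S_\alpha(x)}|a_j^\alpha|
\qquad(j\geq j_0,\ x\in Q_\alpha).
\]
We may assume that $e^{-\kappa_1j_0}\leq1/2$. For $j\geq j_0$, condition \eqref{small} thus implies $A_j\leq e^{-\kappa_1j}(A_j+C_2r^{-j})$. If also $1+C_0r\leq e^{\kappa_1/2}$, we obtain
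\begin{equation}\label{step}
A_jR^j\leq2C_2\,e^{-\kappa_1j/2}.
\end{equation}

Choose $j_1\geq j_0$ with $\sum_{j\geq j_1}2C_2e^{-\kappa_1j/2}\leq\varepsilon_0/2$. Then choose $r$ so small that all the above holds and $\sum_{i=1}^{j_1-1}A_iR^i\leq\varepsilon_0/2$. By induction, \eqref{small} and \eqref{step} hold for all $j\geq j_1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition \ref{converge}, the series $G_t^\infty$ converges near each point of $Q'_\alpha$ with transverse coordinate $t$. The remainder in \eqref{taylor} is at most $(C|t'-t|)^j$, so the sum equals $g$ on $M$ near that point.

A holomorphic function vanishing on a real hypersurface vanishes identically. These local extensions therefore patch, and $T^{1,0}M$ extends to a holomorphic hyperplane field near $M$. Its Frobenius tensor is holomorphic and vanishes on $M$, hence everywhere. The Levi foliation thus extends to a holomorphic foliation.

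It remains to show that $M$ itself is real-analytic. Choose the charts of \S\ref{subsect:max} anew, so that each $w_\alpha$ is constant on the plaques of the extended foliation. For $x\in M$, choose $\alpha$ with $x\in Q'_\alpha$ and put
\[
w_x=p_\alpha(x)\,(w_\alpha-w_\alpha(x)).
\]
Near $x$ we have $M=\{w_x\in\gamma_x\}$, where $\gamma_x$ is a $\Cl^2$ arc through $0$ whose curvature is bounded uniformly in $x$.

Now $\pa_{w_\alpha}$ is a leafwise constant multiple of $\pa_t$. Lemmas \ref{positive} and \ref{max}, applied to $1/p_\alpha$, give $y\in S_\alpha(x)$ with $p_\alpha(y)\leq e^{-\kappa c}p_\alpha(x)$. The holonomy $w_y=H_x(w_x)$ along the plaque therefore satisfies $H_x(0)=0$ and $|H_x'(0)|\leq e^{-\kappa c}$. Up to bounded affine changes, the $H_x$ come from finitely many transition maps. So there are $r>0$ and $\vartheta<1$ such that each $H_x$ is injective on $\{|w|<r\}$ and satisfies $|H_x'|\leq\vartheta$ there.

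Repeat the construction at $y$, and continue. The compositions $H_\nu$ are univalent on $\{|w|<r\}$, and $H_\nu'(0)\to0$. By Koebe's theorem, a subsequence of $H_\nu/H_\nu'(0)$ converges to a univalent map $\phi$. Each $H_\nu$ sends $\gamma_x$ into an arc through $0$ of bounded curvature. After division by $H_\nu'(0)$, a subsequence of these arcs converges to a straight line. Hence $\phi(\gamma_x)$ lies in a line, and $\gamma_x$ is real-analytic.
\end{proof}

\section{An integral formula}\label{sect:integral}

Let $Y$ be a compact connected complex surface with at most isolated quotient singularities, at which we work in uniformizing charts. Let $\F$ be a holomorphic foliation with normal bundle $N$, defined by an $N$-valued $1$-form $\theta$ with isolated zeros. Let $M$ be a nonempty oriented closed real-analytic hypersurface, invariant by $\F$ and disjoint from the singular points of $Y$ and $\F$.

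\begin{Theorem}\label{integral}
In this situation, $N^2\leq0$.
\end{Theorem}

We will express $-N^2$ as the integral of a nonnegative form over $\Omega=Y\setminus M$. The method adapts Simpson's proof of the Bogomolov inequality \cite{Sim} to the Higgs bundle $N^{1/2}\oplus N^{-1/2}$ with field $\theta$. The metric has a pole along $M$, like the Nahm pole of \cite{MW}.

\subsection{A nonnegative form}
Fix a hermitian metric on $Y$, with trace operator $\Lambda$, and put $\Box=\Lambda i\pa\opa$. Let $h$ be a metric on $N$ over an open set. In a local holomorphic frame of squared norm $e^v$, write $\theta_0$ for the coefficient of $\theta$ and put
\[
\eta=ie^v\theta_0\wedge\ol{\theta_0},\qquad\Theta=i\pa\opa v,\qquad \mathcal R=\Theta-\eta .
\]
These forms are independent of the frame.

In a foliated chart $(z,w)$ we use the frame with $\theta_0=dw$. The leafwise form $\beta=(\pa_zv)dz$ is independent of the chart; it is twice the form $\alpha$ of \cite{AB}. As in \cite{De}, differentiation gives
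\[
\pa\eta=\beta\wedge\eta,\qquad i\pa\opa\eta=\Theta\wedge\eta+i\beta\wedge\ol\beta\wedge\eta .
\]
Since $\eta^2=0$, it follows that
\begin{equation}\label{energy}
\mathcal E:=2i\pa\opa\eta-\Theta^2=-\mathcal R^2+2i\beta\wedge\ol\beta\wedge\eta .
\end{equation}
A primitive real $(1,1)$-form on a surface has nonpositive square. So $\Lambda\mathcal R=0$ implies $\mathcal E\geq0$. By continuity this holds also at the singular points of $\F$.

\subsection{A metric with a pole along $M$}
Near $M$ we use foliated charts $B$ in which $M=\{y=0\}$, where $y=\operatorname{Im}w$. Let $h_B$ be the metric with $e^v=1/(2y^2)$. It satisfies $\Theta_B=\eta_B$ and $\beta=0$. Let $\delta>0$ be a smooth function on $\Omega$ that equals the distance to $M$ near $M$.

\begin{Lemma}\label{solve}
There is a smooth metric $h$ on $N|_\Omega$ such that $\Lambda\mathcal R=0$ and
\[
|\nabla^i\log(h/h_B)|=O(\delta^{7/4-i})\qquad(i=0,1,2).
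\]
\end{Lemma}

\begin{proof}
A change of chart $\tilde w=\phi(w)$ is real on the real axis. With $x=\operatorname{Re}w$, we have $\operatorname{Im}\phi=y\phi'(x)+O(y^3)$ and $|\phi'(w)|^2=\phi'(x)^2+O(y^2)$. So the logarithm of the ratio of two metrics $h_B$ is smooth across $M$ and is $O(y^2)$.

A partition of unity gives a metric $\hat h$ on $N|_\Omega$ such that $\log(\hat h/h_B)$ has the same two properties. Then $F=\Lambda\hat{\mathcal R}$ is smooth on $Y$. The function $W=\Lambda\hat\eta\geq0$ satisfies
\[
W=(2+O(\delta))\,\delta^{-2}|\pa\delta|^2,\qquad |\pa\delta|^2:=\Lambda(i\pa\delta\wedge\opa\delta).
\]
For $h=e^\varphi\hat h$, the equation $\Lambda\mathcal R=0$ reads
\begin{equation}\label{pde}
\Box\varphi-(e^\varphi-1)W=-F .
\end{equation}

Solve $\Box\chi=-\sup|F|-1$ in $\Omega$ with zero boundary values. Then $0<\chi\leq C\delta$, and $\chi$, $-\chi$ are a supersolution and a subsolution of \eqref{pde}. Hence \eqref{pde} has a solution $\varphi_\varepsilon$ on $\{\delta>\varepsilon\}$ with zero boundary values and $|\varphi_\varepsilon|\leq C\delta$.

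Take $\delta_0$ small. On $\{\varepsilon<\delta<\delta_0\}$ we can write $e^{\varphi_\varepsilon}-1=\lambda\varphi_\varepsilon$ with $\lambda\geq3/4$. Since $\frac74\cdot\frac34<\frac32$, we have there
\[
(\Box-\lambda W)\,\delta^{7/4}\leq-c_1\delta^{-1/4}
\]
for a constant $c_1>0$. The function $C\delta_0^{-3/4}\delta^{7/4}$ dominates $|\varphi_\varepsilon|$ on the boundary of this region. Its image under $\Box-\lambda W$ is at most $-c_1C/\delta_0\leq-\sup|F|$. By the maximum principle, it dominates $|\varphi_\varepsilon|$ in the whole region.

A subsequence of the $\varphi_\varepsilon$ converges to a solution $\varphi=O(\delta^{7/4})$ on $\Omega$. On balls of radius $\delta/2$, rescaled to unit size, \eqref{pde} has uniformly smooth coefficients and a right-hand side of size $O(\delta^2)$. Interior elliptic estimates give the bounds on the derivatives.
\end{proof}

\subsection{The boundary term}

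\begin{proof}[Proof of Theorem \ref{integral}]
Take $h$ from Lemma \ref{solve} and a smooth metric $h_0$ on $N$ over $Y$. Put $u=\log(h/h_0)$. The form
\[
\Psi=i\pa u\wedge(\Theta+\Theta_0)-2i\pa\eta
\]
is smooth on $\Omega$, and $d\Psi=\mathcal E+\Theta_0^2$. We show that its integral over the boundary of $\{\delta>\varepsilon\}$ tends to zero.

Near $M$, let $a$ be any $(1,0)$-form restricting to $\beta$ on the leaves, and put
\[
T(h,a)=2ia\wedge\Theta-a\wedge da .
\]
In a foliated chart, $a-\pa v$ is a multiple of $dw$. So $da-i\Theta$ is divisible by $dw$, which is the observation behind Bott's vanishing theorem. If $b$ is a multiple of $dw$, then $b\wedge da=ib\wedge\Theta$ and $b\wedge db=0$. Hence
\begin{equation}\label{indep}
T(h,a+b)-T(h,a)=d(a\wedge b).
\end{equation}

Let $a_0$ be such a form for $h_0$, smooth across $M$. Then $a_0+\pa u$ is such a form for $h$. Using $d\pa u=i(\Theta-\Theta_0)$, we compute
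\begin{equation}\label{trans}
T(h,a_0+\pa u)=T(h_0,a_0)+i\pa u\wedge(\Theta+\Theta_0)+d(\pa u\wedge a_0).
\end{equation}

Now let $a$ be the composition of $\beta$ with the orthogonal projection onto the leaves. Since $\pa\eta=a\wedge\eta$, formulas \eqref{indep} and \eqref{trans} show that on $\Omega$, near $M$,
\[
\Psi=(2ia\wedge\mathcal R-a\wedge da)-T(h_0,a_0)+\text{an exact form}.
\]
With $\varphi_B=\log(h/h_B)$, we have
\[
\beta=(\pa_z\varphi_B)dz,\qquad \mathcal R=i\pa\opa\varphi_B-(e^{\varphi_B}-1)\eta_B .
\]
By Lemma \ref{solve}, $a=O(\delta^{3/4})$, while $da$ and $\mathcal R$ are $O(\delta^{-1/4})$. The first term of $\Psi$ is therefore $O(\delta^{1/2})$. The form $T(h_0,a_0)$ is smooth across $M$, so its integral over the boundary of $\{\delta<\varepsilon\}$ tends to zero.

Stokes' theorem now gives
\[
\int_\Omega\mathcal E=-\int_Y\Theta_0^2=-4\pi^2N^2 .
\]
The left-hand side is nonnegative by \eqref{energy}.
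\end{proof}

\section{Levi-flats in projective surfaces}\label{sect:surfaces}

We use the following theorem of Canales Gonz\'alez \cite{CG}:

\medskip
{\it Let $M$ be a real-analytic closed Levi-flat real hypersurface without invariant transverse measure in a projective surface $X$. Then the components of $X\setminus M$ are modifications of Stein spaces, and the Levi foliation extends to a singular holomorphic foliation of $X$.}
\medskip

Together with the Main Theorem and Theorem \ref{integral}, it gives a restriction valid in every projective surface.

\begin{Corollary}\label{algebraic}
Let $M$ be a hypersurface in a projective surface $X$ satisfying the hypotheses of the Main Theorem. Then its Levi foliation extends to an algebraic foliation $\F$ of $X$, nonsingular along $M$, whose normal bundle satisfies $N^2\leq0$.
\end{Corollary}

We record three facts in this situation.
\begin{enumerate}
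\item[(a)] The irreducible curves disjoint from $M$ are finite in number and have negative definite intersection matrix, since $X\setminus M$ is a modification of a Stein space.
\item[(b)] Every irreducible invariant curve is disjoint from $M$. Otherwise it would be a compact leaf of $M$ and would give an invariant measure.
\item[(c)] $N$ has no metric of seminegative curvature near $M$. Otherwise the logarithm of its ratio to the metric of Lemma \ref{positive} would violate the maximum principle on $M$.
\end{enumerate}

We also use two results on the canonical bundle $K_\F=K_X+N$; see \cite[Chapters 2 and 7]{B2}. By Miyaoka's theorem, $K_\F$ is pseudoeffective unless the leaves are rational curves. For a non-invariant irreducible curve $C$, the number $(K_\F+C)\cdot C$ counts tangencies. It is nonnegative, and zero only if $\F$ is everywhere transverse to $C$. This remains true in the presence of quotient singularities: the derivative along $\F$ of an equation of $C$ is still a nonzero section of $(K_\F+C)|_C$.

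\begin{Lemma}\label{nef}
In the situation of Corollary \ref{algebraic}, suppose that $X$ is del Pezzo or that $K_X$ is numerically trivial. Then the curves disjoint from $M$ can be contracted to a projective surface $Y$ with at most quotient singularities, on which $K_\F$ is nef. In the first case $Y$ is a smooth del Pezzo surface. In the second, $K_Y$ is numerically trivial.
\end{Lemma}

\begin{proof}
On a del Pezzo surface, all negative curves are $(-1)$-curves, and contracting one gives a del Pezzo surface. We contract those disjoint from $M$ successively. If $K_X$ is numerically trivial, the curves in (a) are $(-2)$-curves, and they contract to rational double points.

By (b), $Y$ has no invariant curve. The leaves of $M$ are not algebraic, so $K_\F$ is pseudoeffective on $X$, hence on $Y$. Let $C\subset Y$ be an irreducible curve. If $C^2\leq0$, then $K_\F\cdot C\geq-C^2\geq0$. If $C^2>0$, then $C$ is nef, and again $K_\F\cdot C\geq0$.
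\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
(1) Suppose first that $M$ has no invariant measure. The Main Theorem applies with $k=2$. On the surface $Y$ of Lemma \ref{nef}, the bundle $N=K_\F-K_Y$ is the sum of a nef and an ample class. So $N^2>0$, contrary to Theorem \ref{integral}.

Thus $M$ has an invariant measure, which defines a closed positive current $T$. The curvature of $N$ along the leaves is a multiple of the leafwise differential of the global leafwise form $\pa\log|\pa_t|_h$. Hence $T\cdot N=0$, and adjunction gives
\[
T\cdot c_1(T^{1,0}M)=-T\cdot K_X>0 .
\]
By a theorem of Connes (see \cite{Ca}), a surface lamination with an invariant measure of positive Euler characteristic has a spherical leaf. By Reeb stability, $M$ fibers over the circle with spherical leaves. These are disjoint smooth rational curves of self-intersection zero. One of them defines a conic bundle $X\to\C\PP^1$, and the others are fibers of it. This proves (1).

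\smallskip
(2) Passing to a finite \'etale cover, we may assume that $X$ is a K3 or abelian surface. Suppose that $M$ has no invariant measure. The Main Theorem applies with $k=3$. On the surface $Y$ of Lemma \ref{nef}, $N\equiv K_\F$ is nef, so $N^2=0$ by Theorem \ref{integral}.

The pull-back of $N$ to $X$ is a nef rational class of square zero. It is nonzero by (c), because a numerically trivial line bundle has a flat metric. On a K3 or abelian surface, such a class is proportional to the fiber class of an elliptic fibration. The contracted curves are orthogonal to this class, so they lie in fibers.

A general fiber $C$ is non-invariant and satisfies $(K_\F+C)\cdot C=0$. So, apart from finitely many special fibers, all fibers are smooth and transverse to $\F$. Holonomy identifies these fibers biholomorphically, and therefore preserves their flat metrics of area one.

Fix one such fiber $C$. By (b), no leaf of $M$ lies in a fiber. Each leaf thus meets the special fibers in a discrete set, and it meets the closed transversal $M\cap C$. A leafwise path with endpoints on $C$ can be deformed in its leaf to avoid the special fibers. Its holonomy then preserves arc length on $M\cap C$. So arc length is an invariant transverse measure, a contradiction.

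\smallskip
(3) If $M$ has no invariant measure, Corollary \ref{algebraic} gives $N^2\leq0$. When the Picard number is one, this forces $N\equiv0$, contrary to (c).

Finally, suppose that $b_2(X)=1$. An invariant measure defines a nonzero real homology class, which has positive self-intersection. But this class is carried by $M$, and $M$ can be pushed off itself. So its self-intersection is zero, a contradiction.
\end{proof}

\end{document}
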